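# Arbitrarily Accurate Minimum-Entropy Coupling with Scale Partitioning

Claude

*Autonomous unpublished manuscript*

## Abstract

A minimum-entropy coupling of $m$ distributions on $n$ states is a joint distribution with these marginals and the least possible entropy. Computing one is NP-hard. For unrestricted $m$, the best known polynomial-time guarantee is an excess of about $1.22$ bits. The known approximation scheme is polynomial only for constant $m$, which leaves open whether the general problem is APX-hard. We show that it is not, unless $\mathrm P=\mathrm{NP}$. We introduce Scale-Partitioned Coupling (SPC), which under-fills all marginals on a dyadic partition of their states and then couples the residuals greedily. For every $m$, SPC returns an exact coupling with entropy within $\varepsilon$ of the optimum, in time $2^{\tilde O(\min\{m,1/\varepsilon\}/\varepsilon)}$ times a fixed polynomial in the input size. We also obtain a scheme with relative error $\varepsilon$. Finally, under the exponential time hypothesis, we rule out a runtime of $2^{(1/\varepsilon)^{1-\eta}}$ times a polynomial for every $\eta>0$, even with two marginals. The dependence of SPC on $\varepsilon$ is therefore essentially optimal for each fixed $m\ge2$.

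## 1 Introduction and motivation

Many tasks require a random seed to be drawn before we know which of several distributions it must simulate. In channel simulation, the seed is drawn before the channel input. In entropic causal inference, it is the noise that turns a cause into an effect (Kocaoglu et al., 2017). In each case we want the seed to have as little entropy as possible.

**Minimum-entropy coupling.** A seed that can produce each of $p_1,\dots,p_m$ defines a coupling of them, and every coupling is such a seed. Finding the best one is the *minimum-entropy coupling* (MEC) problem. With two marginals, it also describes the most efficient perfectly secure steganography (Schroeder de Witt et al., 2023).

**Limitations of existing algorithms.** MEC is NP-hard already for $m=2$ (Vidyasagar, 2012; Kovačević et al., 2015), so research has focused on additive approximation. The algorithms we know of either lose a constant amount of entropy or need $m$ to be constant.

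**Algorithms for any number of marginals.** Cicalese et al. (2019) obtained an excess of $\lceil\log_2m\rceil$ bits, and Li (2021) reduced this to less than $2$ bits. Analyses of the greedy coupling then gave $\log_2e\approx1.44$ bits (Compton, 2022) and about $1.22$ bits (Compton et al., 2023).

**Higher accuracy with few marginals.** For $m=2$, the greedy coupling is within about $0.53$ bits of the optimum (Compton et al., 2023). Compton (2025) addressed the question of whether MEC is APX-hard or admits an approximation scheme, and achieved excess $\varepsilon$ in time $n^{O(\mathrm{poly}(1/\varepsilon)\exp(m))}$. This answers the question for constant $m$. In the applications above, however, $m$ is the size of an input alphabet and is often comparable to $n$.

**Our contributions.** We settle the question for arbitrary $m$. Our treatment of residual mass resembles that in greedy rejection coding (Flamich et al., 2023). Specifically:

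- We introduce SPC and prove that it returns an exact coupling with entropy within $\varepsilon$ of the optimum, for any number of marginals.
- We bound its runtime by $2^{\tilde O(1/\varepsilon^2)}$ times a polynomial whose degree depends on neither $\varepsilon$ nor $m$.
- For fixed $m$, we improve this factor to $2^{\tilde O(1/\varepsilon)}$. We show that the exponent $1/\varepsilon$ is essentially optimal under the exponential time hypothesis (ETH).
- We deduce an approximation scheme with relative error.

## 2 Background and related work

**Couplings and refinements.** The input consists of rational probability vectors $p_1,\dots,p_m$ on at most $n$ states each, with total bit length $N$. We discard states of probability zero. Unless a base is shown, logarithms are natural and entropies are in nats.

**Definition 1 (Refinement).** Let $q$ be a finite or countable multiset of positive numbers, called *atoms*, with sum $1$. It *refines* $p$ if its atoms can be assigned to the states so that each state $x$ receives total mass $p(x)$.

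The positive entries of a coupling refine every marginal. Conversely, a common refinement yields a coupling once atoms with identical assignments are merged, and merging does not increase entropy. The optimal value is therefore
$$\mathrm{OPT}=\min\Big\{\sum_{v\in q}v\log\frac1v:\ q\text{ refines each of }p_1,\dots,p_m\Big\}.$$
We write $q^*$ for the atoms of an optimal coupling.

**Greedy rejection coding.** The sampler of Harsha et al. (2007) repeatedly accepts as much of the outstanding target mass as it can, and carries the remainder forward. Flamich et al. (2023) run this procedure on nested partitions of the sample space. Exactness comes from never overshooting the target and always accounting for the residual, so the partition can be chosen for speed. They bound the coding cost by an integral involving the mass that is still outstanding. SPC has a similar division of labour. A partition makes the optimisation tractable, and a greedy residual stage makes its output exact.

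**The greedy coupling.** Our residual stage is the procedure of Kocaoglu et al. (2017).

> **Algorithm 1: Greedy coupling**
>
> **Require:** nonnegative vectors $r_1,\dots,r_m$ with equal total mass.
>
> While mass remains:
> 1. For each $i$, let $x_i$ maximise $r_i$. Set $u=\min_i r_i(x_i)$.
> 2. Output an atom of size $u$ at $(x_1,\dots,x_m)$.
> 3. Subtract $u$ from each $r_i(x_i)$.

Every step zeroes an entry, so there are at most $mn$ steps. Bounding its entropy through the remaining mass, as in our Lemma 4, follows Compton (2022) and Compton et al. (2023).

**Approximation schemes for packing.** Refining a marginal amounts to packing atoms into states. We use several standard tools:

- rounding of sizes (Fernandez de la Vega and Lueker, 1981), a form of which Compton (2025) applied to MEC;
- configuration linear programs (Karmarkar and Karp, 1982);
- shifting (Hochbaum and Maass, 1985);
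- rounding at a vertex (Lenstra et al., 1990).

**Approximate packing is not enough.** Two obstacles remain. First, misplacing mass $\eta$ can change the entropy by $\eta\log n$, since that mass may belong to very small states. We must therefore control the scale at which the residual lies, as well as its total. Second, each marginal requires its own discrete packing decisions, and enumerating these jointly takes time exponential in $m$.

## 3 Scale-Partitioned Coupling

### 3.1 Algorithm definition

**Overview.** SPC first searches for a histogram of atom sizes that fits every marginal in a fractional sense. It then places almost all of these atoms, giving priority to small states. Finally, it shrinks the placed atoms slightly and passes the residuals to Algorithm 1.

**The scale partition.** Fix a power of two $K\ge16$, and set
$$\rho=2/K,\qquad \beta=K^{-6},\qquad \mu=K^{-K-7}/n .$$
Let
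$$\mathcal G=\{j2^{-e}:\ j,e\in\mathbb Z,\ K\le j<2K\}\cap(0,1],\qquad \mathcal A=\mathcal G\cap(\mu,1].$$
For each power of two $t\le1$, the interval $(t/2,t]$ contains $K$ points of $\mathcal G$.

The *level* $t(x)$ of a state $x$ of a marginal $p$ is the least power of two that is at least $p(x)$. A *pattern* for $x$ is a multiset of sizes from $\mathcal A\cap(t(x)/K,\,t(x)]$ with sum at most $p(x)$. A pattern has fewer than $K$ entries, drawn from at most $L=K\log_2K$ sizes. Each state thus has $2^{O(K\log K)}$ patterns.

**Definition 2 (Histogram).** A histogram $y$ consists of nonnegative numbers $y_0$ and $(y_a)_{a\in\mathcal A}$, such that
$$y_0+\sum_aay_a=1$$
and $y_a$ is an integer whenever $a>\beta$. Its cost is
$$\mathrm{cost}(y)=y_0\log\frac1\mu+\sum_a y_a\,a\log\frac1a .$$

Here $y_a$ counts atoms of size $a$, and $y_0$ is the mass of all atoms of size at most $\mu$.

**Definition 3 (Plan and fit).** A *plan* for $p$ gives each state a probability distribution over its patterns. This distribution must be a point mass if $t(x)>\beta$. Let $z_a$ be the expected total number of entries of size $a$. Let the *room* $R(x)$ be $p(x)$ minus the expected sum of the pattern of $x$. The histogram $y$ *fits* $p$ if some plan satisfies
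$$z_a\le y_a\qquad\text{for all }a\in\mathcal A,\tag{1}$$
$$\sum_{x:\,t(x)\le t}R(x)\ \le\ y_0+\sum_{a\le t/K}a(y_a-z_a)\qquad\text{for every level $t$ of }p.\tag{2}$$

Condition (2) says that the room in each state can be filled with leftover atoms that are much smaller than that state. The total room equals $y_0+\sum_aa(y_a-z_a)$, so (2) is equivalent to
$$\sum_{a>t/K}a(y_a-z_a)\ \le\sum_{x:\,t(x)>t}R(x).\tag{3}$$
No mass is rounded away in these conditions.

**Algorithm specification.** Algorithm 2 summarises SPC. Its first two steps are specified in the proofs of Lemmas 2 and 3.

> **Algorithm 2: SPC**
>
> **Require:** marginals $p_1,\dots,p_m$ and a parameter $K$.
> 1. **Search.** Find a histogram of low cost that fits every marginal.
> 2. **Place.** Choose one multiset of atoms and assign all of it to the states of each marginal. Let $\lambda_i(x)$ be the mass assigned to state $x$ of $p_i$.
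> 3. **Shrink.** Multiply every atom by $1-\rho$, and set $r_i=p_i-(1-\rho)\lambda_i$.
> 4. **Complete.** Run Algorithm 1 on $r_1,\dots,r_m$. Return the atoms from steps 3 and 4.

### 3.2 Theoretical results

**Accuracy and runtime of SPC.** The following theorems are proved in Appendices A and B. All implicit constants are absolute.

**Theorem 1 (SPC entropy).** *For all $m$ and $n$, SPC returns an exact coupling with entropy at most $\mathrm{OPT}+O(\log K/K)$.*

**Theorem 2 (SPC runtime).** *For $0<\varepsilon<1/2$, SPC computes a coupling with entropy at most $\mathrm{OPT}+\varepsilon$ in time*
$$2^{O(\min\{m,\,1/\varepsilon\}\,\varepsilon^{-1}\log^4(1/\varepsilon))}\,N^{O(1)}.$$

**Relative error.** An additive guarantee is weak when $\mathrm{OPT}$ is tiny. In that regime the greedy coupling is nearly optimal, which gives the next result.

**Corollary 1.** *For $0<\varepsilon<1/2$, a coupling with entropy at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in time $f(\varepsilon)N^{O(1)}$, where $f$ does not depend on $m$ or $n$.*

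**The dependence on $\varepsilon$ is essentially optimal for fixed $m$.** Appendix C proves a lower bound for two marginals. It extends to any larger $m$ by repeating a marginal.

**Theorem 3 (Lower bound).** *Assume ETH and let $\eta>0$. No algorithm approximates $\mathrm{OPT}$ to additive error $\varepsilon$ in time $2^{(1/\varepsilon)^{1-\eta}}N^{O(1)}$, even for $m=2$.*

## 4 Conclusion and Future Work

**Summary.** MEC admits additive and relative approximation schemes for any number of marginals. A gap in the atom sizes lets us treat the discrete decisions of each marginal separately. Placing atoms in small states first lets a greedy residual stage restore exactness at a cost independent of $n$.

**Limitations and further work.** When $m$ is unbounded, our bounds leave the optimal exponent between $(1/\varepsilon)^{1-o(1)}$ and $\tilde O(1/\varepsilon^2)$. The function $f$ in Corollary 1 is doubly exponential. Our results are theoretical, and the constants in SPC are too large for practical use. We also require explicitly listed marginals, which excludes distributions given by autoregressive models.

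## A The search step

**Proof outline.** Lemma 1 modifies an optimal coupling so that its sizes have a gap and its large atoms have a short description. Lemma 2 enumerates these descriptions. It uses the gap to handle the marginals' integrality constraints one marginal at a time.

Call an integer *round* if it equals $j2^e$ for integers $0\le j<2K$ and $e\ge0$. A histogram is *regular* if, for some $\delta\in\{\beta K^{-j}:0\le j<K\}$,

- $y_a=0$ for $\delta/K<a\le\delta$, and
- $y_a$ is round for $a>\delta$.

Every such $\delta$ satisfies $\mu<\delta/K$.

**Lemma 1 (A cheap regular histogram).** *Some regular histogram fits every marginal and has cost at most $\mathrm{OPT}+O(\log K/K)$.*

*Proof.* We split the atoms of $q^*$ in three stages. Splitting preserves refinement. It increases the entropy by the mass of the atom times the entropy of the split proportions.

*Moving to the grid.* From an atom $v$, split off the largest point of $\mathcal G$ that is at most $v$. The remainder is at most $v/K$. Repeat on the remainder, possibly infinitely often. At most $K^{-k}$ of the total mass survives $k$ repetitions. The entropy therefore increases by at most $2h(1/K)=O(\log K/K)$, where $h$ is the binary entropy.

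*Rounding the counts.* Visit the sizes in $\mathcal A$ in decreasing order. If there are currently $c$ atoms of size $a$, let $c'$ be the largest round integer with $c'\le c$, and halve $c-c'\le c/K$ of them. The halves lie in $\mathcal G$. Let $M$ be the total mass halved, counted with multiplicity. The masses found at the visited sizes sum to at most $1+M$, so $M\le(1+M)/K$. The entropy increases by $M\log2=O(1/K)$.

*Opening a gap.* The $K$ candidate intervals $(\delta/K,\delta]$ are disjoint, so one contains atoms of total mass at most $1/K$. Split each of these atoms into $K$ equal parts. The parts lie in $\mathcal G$ and have size at most $\delta/K$. The entropy increases by at most $\log K/K$.

Let $y$ be the histogram of the resulting refinement. It is regular, and its cost is at most the entropy of the refinement. For each marginal, take the pattern of $x$ to consist of its atoms that are larger than both $\mu$ and $t(x)/K$. Then (1) holds. The room of $x$ is exactly the mass of its other atoms, which gives (2). ∎

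**Lemma 2 (Search).** *A histogram of cost at most $\mathrm{OPT}+O(\log K/K)$ that fits every marginal, together with its plans, can be found in time*
$$2^{O(\min\{K^2\log^2K,\ mK\log^3K\})}N^{O(1)}.$$

*Proof.* Call a state *heavy* if $t(x)>\beta$. Each marginal has at most $K^6$ heavy states. The *profile* of a plan records, for each level $t>\beta$ and each size, the number of entries of that size in the patterns of that level.

Conditions (1) and (2) depend on the heavy states only through the profile. A profile consists of $O(K\log^2K)$ integers, each at most $K^7$. There are thus $2^{O(K\log^3K)}$ profiles. We list the attainable ones, with witnessing patterns, by dynamic programming over the heavy states.

Once the profiles and the counts $(y_a)_{a>\beta}$ are fixed, all remaining constraints are linear. The resulting linear programs have size $2^{O(K\log K)}N^{O(1)}$. We approximate the logarithms in the objective to within $1/K$, which changes every cost by at most $1/K$.

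*Few marginals.* Enumerate the $2^{O(K\log^2K)}$ possible vectors $(y_a)_{a>\beta}$, together with a profile for every marginal. Minimise the cost by linear programming in each case. This takes time $2^{O(mK\log^3K)}N^{O(1)}$.

*Many marginals.* Enumerate $\delta$ and the round counts $(y_a)_{a>\delta}$. There are $O(K^2\log K)$ such sizes. Each count is at most $1/\delta$, so it has $O(K^2\log K)$ possible values. This gives $2^{O(K^2\log^2K)}$ cases.

Fix a case, and set $y_a=0$ on $(\delta/K,\delta]$. By (1), we may discard every pattern that uses a size in this gap. Call a state *large* if $t(x)>\delta$ and *small* otherwise. Patterns of large states use only sizes above $\delta/K$, hence only sizes above $\delta$. Patterns of small states use only sizes at most $\delta$, hence only sizes at most $\delta/K$. For each marginal, the constraints therefore separate into two systems.

- The *large system* consists of (1) for $a>\delta$ and (3) for $t>\delta$. It involves only the enumerated counts and the plans of large states.
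- The *small system* consists of (1) for $a\le\delta/K$ and (2) for $t\le\delta$. It involves only $y_0$, the counts $(y_a)_{a\le\delta/K}$ and the plans of small states.

Since $\delta\le\beta$, every integrality constraint belongs to a large system. The $m$ large systems share no unknowns. We solve each separately, by trying all its profiles and solving a linear program for each.

If all large systems are feasible, we minimise the cost subject to the $m$ small systems and the constraint $y_0+\sum_aay_a=1$. This is one linear program. The total time over all cases is $2^{O(K^2\log^2K)}N^{O(1)}$.

Both searches include the histogram of Lemma 1. We run whichever has the smaller time bound and return the cheapest solution found. ∎

## B Correctness of SPC: Theorems 1 and 2

**Organisation of the proof.** Lemma 3 places the atoms while controlling the shortfall on every initial segment of states, ordered by probability. Lemma 4 bounds the entropy of the greedy stage by an integral over scales. We then combine them.

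### B.1 Placing the atoms

For $\sigma>0$, write $X_i(\sigma)=\{x:p_i(x)\le\sigma\}$.

**Lemma 3 (Placement).** *Suppose $y$ fits every marginal. We can compute integers $0\le\hat y_a\le y_a$ and, for each $i$, an assignment of $\hat y_a$ atoms of each size $a$ to the states of $p_i$, whose loads satisfy*
$$\lambda_i(x)\le(1+\rho)p_i(x),\tag{4}$$
$$\lambda_i(X_i(\sigma))\ \ge\ p_i(X_i(\sigma))-y_0-K^5\min\{\sigma,\beta\}\qquad\text{for all }\sigma>0.\tag{5}$$

*Proof.* Put $E=KL\log_2K$, so that $E\le K^3$. Define
$$\hat y_a=\begin{cases}y_a,&a>\beta,\\ \max\{0,\lfloor y_a\rfloor-E-1\},&a\le\beta.\end{cases}$$
These numbers do not depend on the marginal. Fix a marginal and drop the index $i$.

*Making the plan nearly integral.* For each level $t\le\beta$, consider all choices of pattern distributions at that level which preserve its expected number of entries of each size. They form a polytope defined by nonnegativity, one equation per state, and at most $L$ further equations. At a vertex, at most $L$ states have a distribution that is not a point mass. Move to a vertex and call those states *broken*. This preserves every $z_a$ and the total room of every level, so (1) and (2) still hold.

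Each entry in the pattern of an unbroken state provides a *place* for one atom of that size. A size occurs in the patterns of at most $\log_2K$ levels. Each level has at most $L$ broken states, with fewer than $K$ entries each. We thus obtain at least $z_a-E$ places of size $a$, and exactly $z_a$ if $a>\beta$.

*Filling the rooms.* Order the states by increasing probability. Lay their rooms out as consecutive half-open intervals starting at zero.

Cover the same range a second time. Begin with a stretch of length $y_0$. Follow it, in increasing order of $a$, with stretches of length $a(y_a-z_a)$. Cut the stretch for $a$ into $\lfloor y_a-z_a\rfloor$ whole pieces of length $a$ and at most one shorter fragment. Give each piece or fragment to the state whose room contains its left endpoint. Each whole piece provides another place of size $a$.

By (2), anything given to $x$ comes from a size $a\le t(x)/K\le\rho p(x)$. The total length given to $x$ is therefore at most $R(x)+\rho p(x)$. Together with its pattern places, $x$ has places of total size at most $(1+\rho)p(x)$.

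There are at least $\hat y_a$ places of size $a$. For $a\le\beta$ this follows from $z_a-E+\lfloor y_a-z_a\rfloor\ge y_a-E-1$. For $a>\beta$, both $y_a$ and $z_a$ are integers and there are exactly $y_a$ places. Fill any $\hat y_a$ places of each size. This proves (4).

*Bounding the shortfall.* The states of $X(\sigma)$ form an initial segment of our order. Their rooms are covered by the stretch of length $y_0$ and by the pieces and fragments given to them. Hence their expected patterns, pieces and fragments have total mass at least $p(X(\sigma))-y_0$. All of this mass belongs to sizes $a\le\sigma$.

Over all states, the expected patterns, pieces and fragments of size $a$ have mass $ay_a$. Atoms occupy $a\hat y_a$ of it. The unoccupied mass is zero for $a>\beta$, and at most $(E+2)a$ otherwise. Finally,
$$\sum_{a\in\mathcal G,\ a\le v}a\le3Kv\qquad\text{and}\qquad 3K(E+2)\le K^5.$$
Taking $v=\min\{\sigma,\beta\}$ proves (5). ∎

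### B.2 Completing the coupling

**Lemma 4 (Entropy of the greedy stage).** *Run Algorithm 1 on vectors of total mass at most one. Let $M(s)$ be the total mass of output atoms smaller than $s$. Then*
$$M(s)\le\max_i\sum_x\min\{r_i(x),s\},\qquad \sum_u u\log\frac1u=\int_0^1M(s)\frac{ds}s ,$$
*where $r_i$ are the initial vectors and $u$ ranges over the output atoms.*

*Proof.* The output sizes are non-increasing. When the first atom smaller than $s$ is produced, the remaining mass is $M(s)$, and all remaining entries of some vector are smaller than $s$. Entries only decrease, which gives the inequality. The identity follows from $u\log(1/u)=\int_u^1u\,ds/s$. ∎

Since $v\mapsto\min\{v,\sigma\}$ is subadditive and $q^*$ refines every marginal,
$$\sum_x\min\{p_i(x),\sigma\}\ \le\ \sum_{v\in q^*}\min\{v,\sigma\}\qquad\text{for all }i.\tag{6}$$
The right side does not depend on $i$. This is what keeps the error independent of $m$.

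**Proof of Theorem 1.** By (4), the residuals $r_i=p_i-(1-\rho)\lambda_i$ are nonnegative. Their totals are equal because every marginal received the same atoms. Algorithm 1 therefore completes an exact coupling.

The shrunken atoms contribute at most
$$(1-\rho)\sum_ay_a\,a\log\frac1a+\rho\tag{7}$$
to its entropy, because $(1-\rho)\log\frac1{1-\rho}\le\rho$.

For the greedy atoms, take $s>0$ and put $\sigma=s/\rho$. By (5),
$$r_i(X_i(\sigma))\le\rho\,p_i(X_i(\sigma))+(1-\rho)y_0+K^5\min\{\sigma,\beta\}.$$
Every state outside $X_i(\sigma)$ contributes at most $s=\rho\sigma$ to the sum in Lemma 4. Using (6), we obtain
$$M(s)\le\rho\sum_{v\in q^*}\min\{v,s/\rho\}+(1-\rho)y_0+K^5\min\{s/\rho,\beta\}.\tag{8}$$

We use (8) for $s\ge\mu$, and the bound $M(s)\le ns$ for $s<\mu$. For $0<v\le1$,
$$\int_0^1\min\{v,s/\rho\}\frac{ds}s=v\log\frac e{\rho v}.$$
The greedy atoms thus contribute at most
$$\rho\,\mathrm{OPT}+\rho\log\frac e\rho+(1-\rho)y_0\log\frac1\mu+K^5\beta\log\frac e{\rho\beta}+n\mu .\tag{9}$$

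Adding (7) and (9), and substituting the parameters, bounds the entropy by
$$(1-\rho)\,\mathrm{cost}(y)+\rho\,\mathrm{OPT}+O(\log K/K).$$
The two coefficients sum to exactly one, so no error proportional to $\mathrm{OPT}$ arises. Lemma 2 finishes the proof. ∎

**Proof of Theorem 2.** Choose $K=\Theta(\varepsilon^{-1}\log(1/\varepsilon))$ large enough that the error in Theorem 1 is at most $\varepsilon$. Lemma 2 gives the stated time for the search.

Placement computes vertices of polytopes of size $2^{O(K\log K)}N^{O(1)}$, and handles at most $1/\mu=2^{O(K\log K)}n$ atoms per marginal. Completion takes at most $mn$ steps. It only compares and subtracts rationals with a common denominator, so bit lengths remain polynomial. ∎

**Proof of Corollary 1.** Run SPC with additive error $\varepsilon e^{-3/\varepsilon}$. Also run Algorithm 1 directly on the marginals, and return the better coupling. If $\mathrm{OPT}\ge e^{-3/\varepsilon}$, SPC suffices.

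Otherwise, let $1-\gamma$ be the largest atom of $q^*$. Then
$$\gamma\le\log\frac1{1-\gamma}\le\mathrm{OPT}<e^{-3/\varepsilon}.$$
The other atoms have total mass $\gamma$, so $\mathrm{OPT}\ge\gamma\log(1/\gamma)\ge3\gamma/\varepsilon$. Let $V(s)$ be the sum of $\min\{v,s\}$ over these other atoms. Note that $V(s)\ge\min\{\gamma,s\}$.

The first greedy atom has size $1-\gamma_0$ for some $\gamma_0\le\gamma<1/2$. Lemma 4 and (6) give the first of the following bounds, and the size of the first atom gives the others:
$$M(s)\le\begin{cases}V(s)+s,&s<\gamma_0,\\ \gamma_0\le V(s),&\gamma_0\le s\le1-\gamma_0,\\ 1\le V(s)+1-\gamma_0,&s>1-\gamma_0.\end{cases}$$
We have $\int_0^1V(s)\,ds/s\le\mathrm{OPT}+\gamma$. Each of the two extra terms integrates to at most $\gamma_0$. The greedy entropy is therefore at most $\mathrm{OPT}+3\gamma\le(1+\varepsilon)\mathrm{OPT}$. ∎

## C Optimality for fixed $m$: Theorem 3

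**Proof outline.** We encode a formula with $k$ clauses as a packing of items into bins, using integers of size $k^{1+o(1)}$. If the formula is unsatisfiable, many bins must receive parts of split items, and this costs entropy.

The two copies of each item follow the reduction to 4-Partition in Garey and Johnson (1979). The squared norms follow Behrend (1946). Encodings with small integers were developed for scheduling by Chen et al. (2014) and Chen et al. (2022).

We use three published results.

1. Under ETH, satisfiability of 3-CNF formulas with $k_0$ clauses cannot be decided in time $2^{o(k_0)}$ (Impagliazzo et al., 2001).
2. In polynomial time, such a formula can be converted into a 3-CNF formula $\varphi$ with $k\le k_0(\log k_0)^{O(1)}$ clauses, in which each variable occurs $O(1)$ times. Satisfiability is preserved. In the unsatisfiable case, every assignment violates $\Omega(k)$ clauses (Dinur, 2007; Papadimitriou and Yannakakis, 1991).
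3. Let $D=2d-1$. Any two injections $\ell_0,\ell_D$ from a set into $[b]^d$ can be joined by injections $\ell_0,\ell_1,\dots,\ell_D$ such that $\ell_{j-1}$ and $\ell_j$ agree outside a single coordinate $c_j$. The coordinate depends only on $j$, and the injections can be computed in time polynomial in $b^d$ (Beneš, 1965).

### C.1 The construction

**An exact cover instance.** Create an element for each variable and each clause of $\varphi$. Create two more elements, $(o,0)$ and $(o,1)$, for each occurrence $o$ of a variable in a clause. The sets are
$$S_{x,v}=\{x\}\cup\{(o,1-v):o\text{ is an occurrence of }x\},\qquad v\in\{0,1\},$$
$$S_{C,\alpha}=\{C\}\cup\{(o,\alpha(o)):o\text{ is an occurrence in }C\},$$
where $\alpha$ ranges over the assignments to the variables of $C$ that satisfy $C$. A satisfying assignment of $\varphi$ selects an exact cover.

Give each occurrence element weight $w=1$. Give each variable or clause element weight equal to minus its number of occurrences. Every set then has weight zero, and none of its nonempty proper subsets does. The weights of all elements also sum to zero. Let the constant $\Delta$ bound the set sizes, element degrees and absolute weights.

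**Labels.** Take $d=\lceil\sqrt{\log k}\rceil$. Let $b\ge\Delta$ be minimal such that the sets can be given distinct names in $[b]^{d-1}$, and likewise the elements. Number the incidences at each set and at each element by distinct *ports* in $[\Delta]$.

For an incidence $e=(S,u)$, let $\ell_0(e)$ be the name of $S$ followed by the port of $e$ at $S$. Define $\ell_D(e)$ in the same way from $u$. Obtain the intermediate injections from result 3.

**Items and bins.** Replace $e$ by a path from $S$ to $u$ with *segments* $(e,0),\dots,(e,D)$. Each segment supplies two items, with *tags* $0$ and $w(u)$. Each node supplies a bin, with *target*

- $0$ at a set node,
- $w(u)$ at an internal node of the path,
- $(\deg u-1)w(u)$ at an element node $u$.

The vector of segment $(e,j)$ has the following coordinates:

- its label $\ell_j(e)$ and the squared norm $\|\ell_j(e)\|^2$;
- two pairs of coordinates, one for even $j$ and one for odd $j$. The appropriate pair holds digits $c_j$ and $c_{j+1}$ of the label, and the other pair is zero. Undefined digits are taken to be zero;
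- the indicator vector of its *type*, which is $j$ for $0<j<D$, and $j$ together with its port for $j\in\{0,D\}$;
- a constant $1$.

An item has its segment's vector, with a further coordinate equal to its tag plus $\Delta$. A bin has the sum of its incident segments' vectors, with a further coordinate equal to its target plus $\Delta$ times its degree.

Read these vectors as mixed-radix integers. Choose each base just larger than $\Delta$ times the largest item entry in that coordinate, and make the constant coordinate the most significant. Its place value is
$$P\le b^{d+6}2^{O(d)}=k\,2^{O(\sqrt{\log k})}.$$

Items and bins have the same total size $W=O(kdP)$. Indeed, each segment supplies two items and meets two nodes. Moreover, the sum of the tags exceeds the sum of the targets by $\sum_uw(u)=0$. Let $p_1$ and $p_2$ be the item sizes and bin sizes divided by $W$.

**Lemma 5 (Exact fillings).** *If whole items fill a bin exactly, they consist of one item from each incident segment, and their tags sum to its target.*

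*Proof.* A bin of degree $g\le\Delta$ has size below $(g+1)P$, so it holds at most $g$ items. There are then no carries, and the item vectors sum to the bin vector. The incident segments have distinct types, so the bin holds exactly one item of each of those types.

The labels of the incident segments agree outside one coordinate. At a set or element node, this is the port coordinate, which the type determines. At the internal node between segments $j-1$ and $j$, it is $c_j$, which the two parity pairs determine separately for each item. Every item therefore has the intended digit in this coordinate.

Delete that coordinate. The intended labels all become one vector $v$, and the items' labels become $v_1,\dots,v_g$. Equality of the sums gives
$$\sum_iv_i=gv,\qquad\sum_i\|v_i\|^2=g\|v\|^2.$$
Hence $\sum_i\|v_i-v\|^2=0$. Since each $\ell_j$ is injective, the items come from the intended segments. The last claim follows from the tag coordinate. ∎

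### C.2 Proof of Theorem 3

**Satisfiable formulas.** Take an exact cover. For $e=(S,u)$, let $\tau_e\in\{0,1\}$ indicate whether $S$ is selected. Each segment of $e$ sends its item with tag $\tau_ew(u)$ towards $S$, and its other item towards $u$. Every target is met. Thus $p_1$ refines $p_2$, and $\mathrm{OPT}=H(p_1)$.

**Unsatisfiable formulas.** Entropy is concave, so an optimal coupling can be taken at a vertex of the transportation polytope. Its entries are then integer multiples of $1/W$.

Suppose an item of integer size $a$ is split into $g\ge2$ parts $a_1,\dots,a_g$. Every part except a largest one lies in $[1,a/2]$. The item's contribution to $\mathrm{OPT}-H(p_1)$ is therefore
$$\frac1W\sum_ia_i\log\frac a{a_i}\ \ge\ \frac{(g-1)\log2}W\ \ge\ \frac{g\log 2}{2W}.$$
Call a bin *damaged* if it receives part of a split item. If $B$ bins are damaged, then
$$\mathrm{OPT}-H(p_1)\ge\frac{B\log2}{2W}.\tag{10}$$

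Call a clause *clean* if there is no damaged bin on any path starting at one of its sets, or at a set of one of its variables. Each damaged bin affects $O(1)$ clauses.

Consider an undamaged path $e=(S,u)$. By Lemma 5, each segment sends one item in each direction. The internal targets force all items sent towards $S$ to have the same tag, say $\tau_ew(u)$ with $\tau_e\in\{0,1\}$. If all paths at a set are undamaged, its target forces their values $\tau_e$ to agree. We call the set selected if this common value is one. If all paths at an element are undamaged, its target forces exactly one of their values to be one.

For each variable $x$ in a clean clause, exactly one set $S_{x,v}$ is thus selected. Assign $x=v$, and assign the other variables arbitrarily. For a clean clause $C$, exactly one set $S_{C,\alpha}$ is selected. If $o$ is an occurrence of $x$ in $C$, this set covers $(o,\alpha(o))$. Hence $S_{x,1-\alpha(o)}$ is not selected, and $x$ has value $\alpha(o)$. Every clean clause is therefore satisfied.

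It follows that $B=\Omega(k)$. By (10),
$$\mathrm{OPT}-H(p_1)=\Omega\!\left(\frac1{dP}\right)\ge k_0^{-1-o(1)}.$$
An additive approximation with $\varepsilon=k_0^{-1-o(1)}$ distinguishes the two cases, and the instance has size polynomial in $k_0$. A runtime of $2^{(1/\varepsilon)^{1-\eta}}N^{O(1)}$ would decide the original formula in time $2^{o(k_0)}$, contradicting ETH. ∎
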